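\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bff}{\boldsymbol f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\jv}{\langle v\rangle}

\title[The range of long-time existence for wave systems]
{The range of long-time existence for wave systems with derivative nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

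\begin{document}

\begin{abstract}
We study the system $\square\phi=|\psi_t|^p$, $\square\psi=|\phi_t|^q$ in $n$ space
dimensions, with small, smooth, compactly supported data. For $p,q>(n-1)/2$ we prove
global existence above the critical curve, and the sharp lifespan on and below it,
without any symmetry. This covers all powers for $n=2,3$ and proves the Glassey
conjecture for $n=4$. For radial data we obtain the same lifespan in a larger range,
which contains the whole critical curve in every dimension. Apart from endpoints and
even powers, both ranges are optimal for their classes of solutions. In particular,
the Glassey conjecture fails for $C^1$ solutions in every dimension $n\ge5$.
\end{abstract}

\keywords{Glassey conjecture, semilinear wave systems, lifespan, focusing}
\subjclass[2020]{Primary 35L71; Secondary 35L52, 35B33, 35B44}
\maketitle

\section{Introduction}
This paper concerns the Cauchy problem
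\begin{equation}\label{sys}
\begin{cases}
\square\phi=|\psi_t|^p,\qquad \square\psi=|\phi_t|^q,\qquad t>0,\ x\in\R^n,\\
(\phi,\phi_t,\psi,\psi_t)_{t=0}=\ep\bff=\ep(f_\phi,g_\phi,f_\psi,g_\psi),
\end{cases}
\end{equation}
where $\square=\pa_t^2-\Delta$, $n\ge2$, and $\bff$ is smooth and compactly supported.
We always order the equations so that $1<p\le q$. Our aim is to find the powers for
which small solutions live as long as the known blow-up results allow.

If $p=q$ and the two pairs of data agree, the system reduces to
\begin{equation}\label{scalar}
\square\phi=|\phi_t|^p.
\end{equation}
Glassey \cite{G} predicted that all small solutions of \eqref{scalar} are global
exactly when $p>p_G(n)=1+2/(n-1)$. After the radial result of Sideris \cite{S},
Hidano--Tsutaya \cite{HT} and Tzvetkov \cite{Tz} proved this for $n=2,3$. In higher
dimensions Zhou \cite{Z} proved blow-up for $p\le p_G(n)$, and
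Hidano--Wang--Yokoyama \cite{HWY} proved the existence part for radial data and
$p<n/(n-2)$. The problem for general data and $n\ge4$ is recorded as open in \cite{DW}.

For the system, put
\[
m=\frac{n-1}2,\qquad \alpha=\frac{p+1}{pq-1},\qquad \Gamma=\frac{q+1}{pq-1}-m,\qquad
T_\ep=\begin{cases}
\infty,&\Gamma<0,\\
\exp(c\ep^{-(pq-1)}),&\Gamma=0,\ p<q,\\
\exp(c\ep^{-(p-1)}),&\Gamma=0,\ p=q,\\
c\ep^{-1/\Gamma},&\Gamma>0.
\end{cases}
\]
Deng \cite{D} and Kubo--Kubota--Sunagawa \cite{KKS} identified $\Gamma=0$ as the
critical curve for radial data in three dimensions. Ikeda--Sobajima--Wakasa \cite{ISW}
showed, for suitable data in any dimension, that the lifespan is at most $T_\ep$ with a
large constant $c$. The closest earlier work is that of Dai--Liu--Wang \cite{DLW}. They
proved existence up to $T_\ep$, with a small constant $c$, when $n\ge3$, the data are
radial, and $p,q<n/(n-2)$. That range misses part of the critical curve in every
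dimension. We refer to \cite{DLW} for further references, including some nonradial
cases in three dimensions due to Kubo and Takaki.

By a \emph{solution} we mean a locally integrable pair, with $\psi_t\in L^p_{\rm loc}$
and $\phi_t\in L^q_{\rm loc}$, that satisfies \eqref{sys} in the sense of
distributions. Our first theorem removes both the symmetry and the upper bound on the
powers.

\begin{theorem}\label{thm:A}
Let $n\ge2$ and $p>m$. There are $N$, $c>0$ and $\ep_0>0$, depending only on $n,p,q$,
with the following property. If $\bff\in C_c^\infty(B_1)$, $\|\bff\|_{C^N}\le1$ and
$0<\ep\le\ep_0$, then \eqref{sys} has a unique $C^1$ solution on $[0,T_\ep)\times\R^n$.
\end{theorem}

For $n=2,3$ the hypothesis $p>m$ always holds. For $n=4$ it reads $p>3/2$, whereas
$p_G(4)=5/3$. Thus \emph{the Glassey conjecture holds in four dimensions}.

For $p\le m$ we allow the derivatives to be unbounded at $r=|x|=0$. Call $(a,b)$
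\emph{subcritical} if
\begin{equation}\label{sub}
0\le a\le b,\qquad pb<1+a,\qquad qa<1+b,\qquad\text{and $a=b$ when $p=q$}.
\end{equation}
The two strict inequalities say that the nonlinear terms are of lower order for
solutions with $\phi_t=O(r^{-a})$ and $\psi_t=O(r^{-b})$. They imply $a<\alpha$.

\begin{theorem}\label{thm:B}
Let $n\ge4$ and $m-\alpha<p\le m$. For each $a>m-p$ close enough to $m-p$ there are a
subcritical pair $(a,b)$ and constants $N,C,c,\ep_0$ with the following property. If
$\bff\in C_c^\infty(B_1)$ is radial, $\|\bff\|_{C^N}\le1$ and $0<\ep\le\ep_0$, then
\eqref{sys} has a radial solution of finite energy on $[0,T_\ep)\times\R^n$, supported
in $r\le t+1$, with
\[
|\pa\phi|\le C\ep r^{-a},\qquad |\pa\psi|\le C\ep r^{-b}.
\]
If $(q-1)(m-p)<1$, then $b=a$, and the solution is unique among those with this support
and with $|\phi_t|+|\psi_t|=O(r^{-a})$.
\end{theorem}

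\begin{remark}
If $\Gamma\ge0$, then $\alpha=p(\Gamma+m)-1>m-p$. So for radial data the two theorems
give the sharp lifespan in the \emph{entire} blow-up region, in every dimension. They
also cover all the powers in \cite{DLW}, with uniqueness, because $q<n/(n-2)$ implies
$(q-1)(m-p)<1$, and $\alpha\ge1/(q-1)$.
\end{remark}

One would like to remove the remaining conditions on $p$. This cannot be done.

\begin{theorem}\label{thm:C}
Suppose that $p<m$ and that $p$ is not an even integer.
\begin{enumerate}
\item[(i)] Let $(a,b)$ be subcritical with $a<m-p$. For all $M,N$ and $\eta>0$ there is
a radial $\bff\in C_c^\infty(B_\eta)$ with $\|\bff\|_{C^N}\le\eta$ such that
\eqref{sys}, with $\ep=1$, has no radial solution on $[0,\eta)\times\R^n$ satisfying
\begin{equation}\label{Mbound}
|\phi_t|\le Mr^{-a},\qquad|\psi_t|\le Mr^{-b}.
\end{equation}
\item[(ii)] There is $\bff\in C_c^\infty(B_1)$ such that, for every rational $\ep>0$
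and every $T>0$, \eqref{sys} has no solution on $[0,T)\times\R^n$ with $\phi_t,\psi_t$
locally bounded.
\end{enumerate}
When $p=q$, both statements also hold for \eqref{scalar}.
\end{theorem}

By (ii), the threshold $p=m$ in Theorem~\ref{thm:A} is optimal. Since $p_G(n)<m$ for
$n\ge5$, \emph{the Glassey conjecture fails for $C^1$ solutions in all these
dimensions}. By (i), the exponent $m-p$ in Theorem~\ref{thm:B} is optimal. So is the
threshold $p=m-\alpha$, since below it every subcritical pair has $a<m-p$.

For some powers, passing to weaker solutions does not help either.

\begin{theorem}\label{thm:D}
Let $p\ge3$ be an odd integer with $p+1+\frac1{p-1}<m$; for example, $p=3$ and
$n\ge11$. There are radial $f,g\in C_c^\infty(\R^n)$ such that, for all small $\ep>0$,
equation \eqref{scalar} with data $\ep(f,g)$ has a smooth solution in the cone
$\{t\ge0,\ t+r\le1\}$, and this solution has no extension to a solution on
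$[0,1)\times\R^n$.
\end{theorem}

\begin{remark}
We do not decide whether the thresholds above are attained, and even powers, for which
the nonlinearity is smooth, are excluded from Theorem~\ref{thm:C}. Uniqueness in
Theorem~\ref{thm:B} is left open when $(q-1)(m-p)\ge1$. For nonradial data and $p$ near
$p_G(n)$, $n\ge5$, we do not know whether global solutions with unbounded derivatives
exist. Finally, our data are smooth and compactly supported, as in \cite{ISW}, while
\cite{DLW} allows weighted $H^2$ data.
\end{remark}

Let us explain where the thresholds come from. The map $h\mapsto|h|^p$ preserves
$H^s\cap L^\infty$ for $s<p+\frac12$, and pointwise decay needs $s>n/2$ vector fields.
These conditions are compatible exactly when $p>m$. We therefore use the vector fields
of Klainerman \cite{Kl} to a fractional order. In the other direction, if $\psi_t$
vanishes along part of an incoming cone, then $|\psi_t|^p$ leaves a singularity of
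order $p$ on that cone. Focusing at the vertex costs $m$ derivatives and produces the
growth $r^{p-m}$. For radial solutions only incoming singularities focus, so in
Theorem~\ref{thm:B} we measure regularity only across incoming cones.

Loss of smoothness caused by a power nonlinearity was studied for heat and
Schr\"odinger equations by Cazenave--Dickstein--Weissler \cite{CDW} and by
Pineau--Taylor \cite{PT}, who found the sharp Sobolev thresholds.
Joly--M\'etivier--Rauch \cite{JMR} studied the focusing of spherical waves with a
nonlinearity in $\phi_t$; there the oscillations are put into the data. The last step
in the proof of Theorem~\ref{thm:D} adapts Zhou's argument \cite{Z} along a
characteristic strip.

Section~\ref{s2} collects notation and preliminary facts. Section~\ref{s3} contains the
linear estimates. The existence theorems are proved in Section~\ref{s4}, and the
nonexistence theorems in Section~\ref{s5}.

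\section{Preparation}\label{s2}
\subsection{Notation}
We write $\pa=(\pa_t,\nabla_x)$, $\jv=(1+v^2)^{1/2}$, and
\[
u=\frac{t-r}2,\qquad v=\frac{t+r}2,\qquad \pa_u=\pa_t-\pa_r,\qquad\pa_v=\pa_t+\pa_r.
\]
For radial $h$ we have
\begin{equation}\label{rad}
r^m\square h=(\pa_u\pa_v+c_nr^{-2})(r^mh),\qquad c_n=m(m-1).
\end{equation}
The operator $\square^{-1}$ solves the wave equation with zero data. We fix a smooth
function $\theta$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[4,\infty)$. When
$T_\ep=\infty$, $\theta(\cdot/T_\ep)$ means $1$.

If $\phi_t$ and $\psi_t$ are bounded in a backward cone, the local energy inequality
and Gronwall's lemma show that the solution is determined there by its data. We refer
to this as \emph{local uniqueness}.

\subsection{Composition estimates}
Let $\mu>1$ and let $h$ be real-valued. We use the theorem of Kateb \cite{Ka} for
$B^s_{2,2}=H^s$ (see also \cite{PT}): in any dimension $d$,
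\begin{equation}\label{kateb}
\big\||h|^\mu\big\|_{H^s(\R^d)}\lesssim\|h\|_{L^\infty}^{\mu-1}\|h\|_{H^s(\R^d)},
\qquad 0<s<\mu+\tfrac12.
\end{equation}
The chain rule and interpolation give the elementary counterpart on a unit interval:
\begin{equation}\label{holder}
\big\||h|^\mu\big\|_{C^{k,\sigma}}\lesssim\|h\|_{L^\infty}^{\mu-1}\|h\|_{C^{k,\sigma}},
\qquad k\ge1,\quad 0<\sigma\le1,\quad k+\sigma\le\mu.
\end{equation}

\subsection{The lifespan}
As in \cite{DLW}, we keep $\psi$ of size $\ep$ and let $\phi$ grow. Set
\[
\kappa_p=1-m(p-1),\qquad\kappa_q=1-m(q-1),\qquad
\Lambda_j=\sum_{i=0}^j2^{\kappa_pi},\qquad A_j=\ep+\ep^p\Lambda_j.
\]
Since $\kappa_p<1$, we have $A_j\le A_{j+1}\le3A_j$ and $A_j\lesssim\ep2^j$.

\begin{lemma}\label{lem:life}
Given $\eta>0$, one can choose $c$ and then $\ep_0$ so that $T_\ep\ge2$ and
\[
\sum_{i\ge0,\ 2^i\le16T_\ep}2^{\kappa_qi}A_i^q\le\eta\ep\qquad(0<\ep\le\ep_0).
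\]
\end{lemma}

\begin{proof}
Let $2^J=16T_\ep$. After division by $\ep$, the sum is at most a constant times
\[
\ep^{q-1}\sum_{i\le J}2^{\kappa_qi}+\ep^{pq-1}\sum_{i\le J}2^{\kappa_qi}\Lambda_i^q.
\]
We have $\kappa_q\le\kappa_p$, $\kappa_q+q\kappa_p=(pq-1)\Gamma$ and
$\kappa_q\le(q-1)\Gamma$. If $\Gamma<0$, both series converge. In the other three cases
the expression is bounded by a constant times
\[
\ep^{q-1}+\ep^{pq-1}J,\qquad \ep^{p-1}J+(\ep^{p-1}J)^{p+1},\qquad
(\ep2^{\Gamma J})^{q-1}+(\ep2^{\Gamma J})^{pq-1},
\]
in the order in which they appear in the definition of $T_\ep$. Each is small when $c$
and $\ep$ are small.
\end{proof}

\section{Weighted energy and pointwise estimates}\label{s3}
We state two linear estimates, and then prove them in turn.

For the first one, move the initial time to $t=2$. In $\{r<t\}$ use the coordinates
$\tau=\log_2t$ and $z=x/t\in B_1$. The scaling field and the boosts become
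\[
S=t\pa_t+r\pa_r=\frac{\pa_\tau}{\ln2},\qquad
L_i=t\pa_i+x_i\pa_t=V_i+z_iS,\qquad V_i=\pa_{z_i}-z_i\,z\cdot\pa_z.
\]
Let $\cM$ be $B_1$ with the metric in which $V_1,\dots,V_n$ are orthonormal. With
$|z|=\tanh y$, this metric is $dy^2+\tanh^2y\,d\Theta^2$, so $\cM$ has a cylindrical
end and bounded geometry. Its volume element is $\omega^{-2}dz$, where
$\omega=(1-|z|^2)^{1/2}$, and $V_i\omega=-z_i\omega$. The Sobolev norms on $\cM$ and
$\R\times\cM$ are $\ell^2$ sums of Euclidean norms over a uniform family of charts, and
they form complex interpolation scales \cite[Chapter~7]{Tr}. The same holds on
$I_j\times\cM$, where $I_j=[j,j+2]$, by reflection in $\tau$. For $j\ge1$ define
\[
\|h\|_{\cH^s_j}=2^{nj/2}\|\omega h\|_{H^s(I_j\times\cM)},\qquad
\|h\|_{\cE^s_j}=\|h\|_{\cH^s_j}+2^{nj/2}\sup_{\tau\in I_j}\|\omega h(\tau)\|_{H^s(\cM)}.
\]

\begin{proposition}\label{prop:A}
Let $n/2<s<\mu+\frac12$, $\mu>1$ and $N\ge s+2$. Let $F$ and $h$ be real-valued and
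supported in $\{r\le t-1\}$. If $\square\phi=F$ for $t\ge2$, with data at $t=2$
supported in $B_1$ and of $C^N$ norm at most $\ep$, then
\begin{equation}\label{linA}
\|\pa\phi\|_{\cE^s_j}\lesssim\ep+\sum_{i\le j+1}2^i\|F\|_{\cH^s_i}.
\end{equation}
Moreover,
\begin{equation}\label{nonA}
\|h\|_{L^\infty(I_j\times\cM)}\lesssim2^{-mj}\|h\|_{\cE^s_j},\qquad
\big\||h|^\mu\big\|_{\cH^s_j}\lesssim2^{-m(\mu-1)j}\|h\|_{\cE^s_j}^\mu.
\end{equation}
\end{proposition}

For the second estimate the initial time is $t=0$ and $n\ge4$. Fix $0<a<m$ such that
$\gamma=m-a$ is not an integer. For a radial function $h$ put
\[
\cN h(u,v)=\|h(u,v+r\,\cdot)\|_{C^\gamma([0,1])},\qquad r=v-u>0.
\]
Write $\pa_t\square^{-1}=\cK_1+\cK_2$, where
\[
\cK_1F(u,v)=\frac1{2r^m}\int_0^r\rho^mF(u,u+\rho)\,d\rho
\]
is the part carried directly along outgoing rays.

\begin{proposition}\label{prop:B}
Let $a\le e\le m$ and $d<1+e$. Let $F$ be radial, continuous for $r>0$ and supported in
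$\{t\ge r/4\}$. Suppose that $\cN F\le\mu_j(2^j/r)^d$ whenever $t\ge0$ and
$2^j\le\jv<2^{j+1}$. Then, for $t\ge0$, each of $\pa_u\square^{-1}F$,
$\pa_v\square^{-1}F$, $\cK_1F$ and $\cK_2F$ satisfies
\begin{equation}\label{linB}
\cN(\,\cdot\,)\lesssim\jv^{e-m}r^{-e}\sum_{2^j\lesssim\jv}2^{(m+1)j}\mu_j.
\end{equation}
For fixed $(\mu_j)$, the functions $\cK_2F$ are equicontinuous on compact subsets of
$\{r>0\}$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:A}}
Let $Z=\{S,L_1,\dots,L_n\}$. Since $dx=t^n\omega^2\,d\mathrm{vol}_{\cM}$, we have for
integers $k\ge0$
\[
\|h\|_{\cH^k_j}^2\approx2^{-j}\int_{2^j}^{2^{j+2}}\|Z^{\le k}h(t)\|_{L^2(r<t)}^2\,dt,
\qquad
\|h\|_{\cE^k_j}\lesssim\sup_{t}\|Z^{\le k}h(t)\|_{L^2}.
\]
The free solution is therefore bounded by $\ep$, by the energy estimate commuted with
$Z$.

Take a partition of unity $\beta_i(\tau)$ on $[1,\infty)$, with uniformly bounded
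derivatives and $\operatorname{supp}\beta_i\subset I_i$. Take also $\chi=\chi(t-r)$,
equal to $1$ for $t-r\ge1$ and to $0$ for $t-r\le1/2$. All $Z$-derivatives of $\chi$
are bounded for $t\ge2$. Consider the linear operator
$P_iG=\pa\square^{-1}(\beta_i\chi G)$ on arbitrary $G\in\cH^k_i$. The commuted energy
estimate and the Cauchy--Schwarz inequality in $t$ give
\[
\sup_t\|Z^{\le k}P_iG(t)\|_{L^2}\lesssim2^i\|G\|_{\cH^k_i}.
\]
When $i=1$, the initial values of the commuted fields contain derivatives of $\chi G$
of order at most $k-1$. They are controlled by the trace theorem, because the $Z$-norms
are equivalent to the usual ones on $\{t\le8,\ t-r\ge1/2\}$. Interpolation between
$k=0$ and $k=\lceil s\rceil$, applied to the spacetime norm and to each slice, shows
that $P_i:\cH^s_i\to\cE^s_j$ has norm $O(2^i)$. Also $P_iG=0$ on $I_j$ if $i>j+1$.
Since $F=\sum_i\beta_i\chi F$, we obtain \eqref{linA}.

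On the support of $h$ we have $\omega^2\ge1/t$. The embedding
$H^s(\cM)\subset L^\infty$ now gives the first bound in \eqref{nonA}. For the second,
extend $h$ in $\tau$ by a higher-order reflection, which is bounded on $L^\infty$ and
on $H^s$. Apply \eqref{kateb} in each chart. There $\omega$ is comparable to a
constant, and its logarithmic derivatives are bounded. Summing in $\ell^2$ yields
$\||h|^\mu\|_{\cH^s_j}\lesssim\|h\|_{L^\infty(I_j\times\cM)}^{\mu-1}\|h\|_{\cH^s_j}$.
\qed

\subsection{Proof of Proposition~\ref{prop:B}}
For a function $g$ on $\R$, set
\[
\cA g(u,v)=\int_0^1g(u+sr)\,(s(1-s))^{m-1}\,ds.
\]
Up to a constant this is the mean of the plane waves $g((t+x\cdot\xi)/2)$ over
$|\xi|=1$. So it is a free wave on all of $\R^{1+n}$.

\begin{lemma}\label{lem:abel}
Let $f$ be supported in $[1,4]$ with $\|f\|_{C^\gamma}\le1$, and let
$U(s)=\int_0^s\rho^mf(\rho)\,d\rho$. There is a distribution $g$, linear in $f$ and
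supported in $[1,\infty)$, such that $\cA g(0,v)=v^{-m}U(v)$ and
\begin{equation}\label{abel}
\cN(\pa_u\cA g)+\cN(\pa_v\cA g)\lesssim(1+r^{-a})(1+u)^{-m-1}(1+u+r)^{-m},
\qquad u\ge0.
\end{equation}
The functions $\pa_u\cA g$ and $\pa_v\cA g$ are equicontinuous on compact subsets of
$\{r>0\}$.
\end{lemma}

\begin{proof}
Let $I^\lambda$ be the Riemann--Liouville integral of real order $\lambda$, and let
$\mathcal C^\sigma=B^\sigma_{\infty,\infty}$. On distributions supported in a
half-line, $I^\lambda$ maps $\mathcal C^\sigma_{\rm loc}$ to
$\mathcal C^{\sigma+\lambda}_{\rm loc}$. The identity $\cA g(0,v)=v^{-m}U(v)$ is an Abel
equation, with solution
\[
g=C_m\,s^{1-m}I^{-m}(s^{m-1}U).
\]
Hence $g'$ is locally bounded in $\mathcal C^{-a}$. Since $I^{-m}s_+^{m-1}$ is a
multiple of $\delta_0$, for $s>4$ we may replace $s^{m-1}U$ in this formula by
$s_+^{m-1}(U-U(4))$, which is supported in $[0,4]$. It follows that $g'=k_1+k_2$, where
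\[
\operatorname{supp}k_1\subset[1,6],\qquad\|k_1\|_{\mathcal C^{-a}}\lesssim1,\qquad
|k_2^{(l)}(s)|\lesssim_l(1+|s|)^{-2m-1-l}.
\]
Both $\pa_u\cA g$ and $\pa_v\cA g$ have the form $Gk_1+Gk_2$, with
\[
Gk=r^{-2m}\int k(s)(s-u)_+^{\mu}(v-s)_+^{\nu}\,ds,\qquad\{\mu,\nu\}=\{m-1,m\}.
\]

Let $D=1+u$. The function $Gk_2$ is smooth. Each $(r\pa_v)^lGk_2$ is $O(D^{-2m-1})$ for
$r\le D$, and $O(r^{\nu-2m}D^{\mu-2m})=O(r^{-m}D^{-m-1})$ for $r\ge D$.

The function $Gk_1$ vanishes for $u>6$. When $r\approx1$, split $k_1$ by a smooth
cutoff that separates $u$ from $v$. One piece gives a (reflected) fractional integral
of order $\mu+1$ in the variable $u$, which depends smoothly on the parameter $v$. The
other gives one of order $\nu+1$ in $v$, which depends smoothly on $u$. Both orders are
at least $m$, so $Gk_1$ is bounded in $C^\gamma$, jointly in $(u,v)$. When $r\ge20$,
only the first piece is present, and its smooth factor $r^{-2m}(v-s)^\nu$ is
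$O(r^{-m})$ together with its derivatives in $s$ and $r\pa_v$. When $r\le1$, dilate by
$r$ about $u$ and use $\|k_1(u+r\,\cdot)\|_{\mathcal C^{-a}}\lesssim r^{-a}$. This
proves \eqref{abel} and the equicontinuity.
\end{proof}

Suppose first that $F$ has compact support in $1\le r\le4$, with
$\|F(u',\cdot)\|_{C^\gamma}\le1$ for all $u'$. Let $g_{u'}$ be given by the lemma for
$f=F(u',u'+\cdot)$. We claim that
\begin{equation}\label{rep}
\square^{-1}F(u,v)=\int_{-\infty}^u\cA g_{u'}(u-u',v-u')\,du'.
\end{equation}
By mollification we may assume that $F$ is smooth. For $r>0$ the right side solves the
equation, by \eqref{rad} and the formula for $\cA g_{u}(0,\cdot)$. For $r<1$ the upper
limit may be replaced by $+\infty$, so it is a free wave near the axis. It also
vanishes in the distant past. This proves \eqref{rep}. Differentiating in $u$ produces
the boundary term $2\cK_1F$, for which $\cN(\cK_1F)\lesssim(1+r)^{-m}$. All other terms
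in the first derivatives are integrals in $u'$ of the functions in \eqref{abel}.

In general, decompose $F=\sum F_{R,V}$ smoothly, with $R\le r\le4R$ and $\jv\approx V$
on the support of $F_{R,V}$. Here $R$ and $V\ge1$ are dyadic, and $R\lesssim V$. Let
$\mu_V$ be the sum of the $\mu_j$ with $2^j\approx V$. Rescale by $R$ and integrate
\eqref{abel} over the support, where $|u'|\lesssim V$. The contribution of $F_{R,V}$ to
the left side of \eqref{linB} vanishes unless $V\lesssim\jv$, and it is at most a
constant times
\[
\mu_VR\Big(\frac VR\Big)^d\Big(1+\frac{R^a}{r^a}\Big)\times
\begin{cases}(1+r/R)^{-m},&\jv\approx V,\\(R/v)^m,&v\gg V.\end{cases}
\]
Since $a\le e\le m$ and $r\le2v$, both expressions are
$O\big(\mu_VV^{d+m-e}R^{1+e-d}\jv^{e-m}r^{-e}\big)$. Summing over $R\lesssim V$ and
then over $V$ gives \eqref{linB}. The series converges locally uniformly in $\{r>0\}$,
so equicontinuity follows from the lemma. \qed

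\section{Proof of the existence theorems}\label{s4}
\subsection{General data}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $n/2<s<p+\frac12$, which is possible because $p>m$. Move the initial time to $t=2$,
and multiply both nonlinearities by $\theta(t/T_\ep)$. This multiplier is uniformly
bounded on each $\cH^s_j$, and equals $1$ on the time interval of interest. Form the
Picard iterates, starting from zero. They are supported in $r\le t-1$. Suppose that one
of them satisfies
\begin{equation}\label{boot}
\|\pa\phi\|_{\cE^s_j}\le K'A_j,\qquad\|\pa\psi\|_{\cE^s_j}\le K\ep\qquad(j\ge1).
\end{equation}
By Proposition~\ref{prop:A}, the next one satisfies
\begin{equation}\label{close}
\|\pa\phi\|_{\cE^s_j}\le C\ep+CK^p\ep^p\Lambda_{j+1},\qquad
\|\pa\psi\|_{\cE^s_j}\le C\ep+CK'^q\sum_{2^i\le16T_\ep}2^{\kappa_qi}A_i^q.
\end{equation}
Take $K=2C$, then $K'$ large, and then $c$ and $\ep_0$ from Lemma~\ref{lem:life} with
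$\eta=K'^{-q}$. Then \eqref{boot} holds for all the iterates.

By \eqref{nonA}, their time derivatives are uniformly bounded on each finite time
interval. The energy norms $E_l(t)$ of successive differences therefore satisfy
$E_{l+1}(t)\le C\int_2^tE_l$, and the iterates converge in the energy norm. Their first
derivatives are bounded in $L^\infty_tH^s_x$ on finite intervals, with $s>n/2$. By
interpolation they converge in $C_tH^{s'}_x$ for $n/2<s'<s$. The limit is a $C^1$
solution, and it is unique by local uniqueness.
\end{proof}

\subsection{Radial data}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{Step 1: the exponents.} Take $a>m-p$ so close to $m-p$ that $a<\alpha$ and
$\gamma=m-a\in(1,p)$ is not an integer. If $(q-1)a<1$, put $b=a$. This case always
occurs when $p=q$. Otherwise take $b$ slightly larger than $qa-1$. Since $a<\alpha$,
the pair $(a,b)$ is subcritical. Also $b\le qa$.

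We may arrange that $b<m$, because $qa-1<m$. Indeed, if $\Gamma\le0$, then
$qa-1<q\alpha-1=\Gamma+m\le m$. If $\Gamma>0$, then $qa<q(mp-1)<m+1$.

\emph{Step 2: the initial layer.} We first solve \eqref{sys} in the region
$0\le t\le r/2$. The part with $R\le r\le2R$ depends only on the data in
$R/2\le r\le3R$, and only $R\le2$ matters. After rescaling by $R$, the functions
$\phi_t\pm\phi_r$ and $\psi_t\pm\psi_r$ satisfy a semilinear hyperbolic system in one
space variable, with uniformly smooth coefficients. Integration along characteristics
and \eqref{holder} give, for small $\ep$, a solution $(\phi^0,\psi^0)$ whose first
derivatives have rescaled $C^\gamma$ norms $O(\ep)$, uniformly in $R$. In particular
$|\phi^0-\ep f_\phi(0)|\lesssim\ep r$.

Let $\chi=\chi(t/r)$ be smooth, equal to $0$ for $t\le r/4$ and to $1$ for $t\ge r/3$.
Let $\zeta$ be smooth and radial, supported in $t^2+r^2<1$, and equal to $1$ near the
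origin. Put
\[
\phi^\flat=\ep f_\phi(0)\zeta+(1-\chi)(\phi^0-\ep f_\phi(0)\zeta),
\]
and define $\psi^\flat$ in the same way. These functions are supported in a fixed
bounded subset of $\{r\le t+1\}$, and they solve \eqref{sys} for $t\le r/4$. Both
satisfy $\cN(\pa\phi^\flat)\lesssim\ep$ and $\cN(\square\phi^\flat)\lesssim\ep/r$.

\emph{Step 3: an invariant set.} Let $\cS$ consist of the pairs $(w_1,w_2)$ of radial
functions that are continuous for $r>0$, supported in $\{t\ge r/4,\ r\le t+1\}$, and
satisfy
\[
\cN w_1\le K'A_j\jv^{a-m}r^{-a},\qquad\cN w_2\le K\ep\jv^{b-m}r^{-b}
\qquad(t\ge0,\ 2^j\le\jv<2^{j+1}).
\]
For $w\in\cS$ define
\[
F_1=\theta(v/T_\ep)|w_2+\psi^\flat_t|^p-\square\phi^\flat,\qquad
F_2=\theta(v/T_\ep)|w_1+\phi^\flat_t|^q-\square\psi^\flat,
\]
and $\mathcal T_lw=(\cK_lF_1,\cK_lF_2)$ for $l=1,2$. The $F_i$ have the same support
property as the $w_i$, and $\cK_1$, $\cK_2$ preserve that property.

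Use \eqref{holder} and Proposition~\ref{prop:B}, with $(d,e)=(pb,a)$ for the first
power and $(d,e)=(qa,b)$ for the second. For $\square\phi^\flat$ and
$\square\psi^\flat$ use $d=1$. The resulting constants are those on the right sides of
\eqref{close}, with $j+1$ replaced by $j+O(1)$. Choosing $K,K',c,\ep_0$ as before, we
obtain $\mathcal T_1\cS+\mathcal T_2\cS\subset\cS$.

\emph{Step 4: the fixed point.} Since $A_j\lesssim\ep2^j$ and $\gamma>1$, the elements
of $\cS$ satisfy $|w_1|\lesssim\ep r^{-a}$ and $|w_2|\lesssim\ep r^{-b}$. Let
$\delta=m-b$ and
\[
\|w\|_*=\sup e^{-v}\big(r^{a+\delta}|w_1|+r^{b+\delta}|w_2|\big).
\]
The set $\cS$ is convex, closed and bounded for this norm. On $\cS$, convergence in
this norm is the same as locally uniform convergence in $\{r>0\}$. By
Proposition~\ref{prop:B}, $\mathcal T_2\cS$ is precompact. The map $\mathcal T_2$ is
continuous into distributions, and hence continuous. The formula for $\cK_1$ shows that
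the Lipschitz constant of $\mathcal T_1$ is at most a constant times
\[
\sup_{r>0}\int_0^r\big(\ep^{p-1}\rho^{a-pb}+\ep^{q-1}\rho^{b-qa}\big)e^{\rho-r}\,d\rho.
\]
Both powers of $\rho$ lie in $(-1,0]$, so $\mathcal T_1$ is a contraction for small
$\ep$.

Krasnoselskii's theorem on the sum of a contraction and a compact continuous map now
gives $w=\mathcal T_1w+\mathcal T_2w$ in $\cS$. Then
$\phi=\phi^\flat+\square^{-1}F_1$ and $\psi=\psi^\flat+\square^{-1}F_2$ solve
\eqref{sys} for $t<T_\ep$. The bounds for $\pa\phi$ and $\pa\psi$ follow from
\eqref{linB}. The energy is finite because $a,b<m$.

\emph{Step 5: uniqueness.} Suppose $(q-1)(m-p)<1$. We may take $(q-1)a<1$ and $b=a$.
Put $\lambda=(q-1)a/2\in(0,1/2)$. On a time interval of length $T$, the local energy
estimate \cite[Lemma~3.2]{HWY} gives
\[
\|r^{-\lambda}\pa\square^{-1}F\|_{L^2_{t,x}}\lesssim T^{1-2\lambda}
\|r^\lambda F\|_{L^2_{t,x}}.
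\]
Let $h$ be the difference of two solutions. On bounded time intervals,
$|\square h|\lesssim r^{-2\lambda}|h_t|$ and $r^{-\lambda}h_t\in L^2$. Hence $h=0$, by
successive short steps in time.
\end{proof}

\section{Proof of the nonexistence theorems}\label{s5}
For a radial solution put $Y_1=r^m\phi_t$ and $Y_2=r^m\psi_t$. Differentiating
\eqref{sys} in $t$ and using \eqref{rad}, we find
\begin{equation}\label{Y}
\pa_u\pa_vY_i+c_nr^{-2}Y_i=\tfrac12(\pa_u+\pa_v)F_i,\qquad
F_1=r^{m-mp}|Y_2|^p,\quad F_2=r^{m-mq}|Y_1|^q.
\end{equation}
Integrated over a small characteristic rectangle away from the axis, this is a Volterra
system, and its bounded solutions are obtained by Picard iteration.

\subsection{An obstruction on incoming cones}
\begin{lemma}\label{lem:rigid}
Let $p,q,a,b$ be as in Theorem~\ref{thm:C}(i). For each $M$ the following holds if
$r_0=2v_0\in(0,1)$ is small enough. Let $(\phi,\psi)$ be a radial solution on
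$[0,r_0)\times\R^n$ that satisfies \eqref{Mbound} and has smooth data with
$g_\phi(r_0)g_\psi(r_0)\ne0$. Then $\psi_t(u,\cdot)$ is $C^1$ near $v_0$ for almost
every $u\in(-v_0,v_0)$, and the set
\[
\{u:\ \psi_t(u,v_0)=0,\ \pa_v\psi_t(u,v_0)\ne0\}
\]
has measure zero.
\end{lemma}

\begin{proof}
Write $p=k+\sigma$ with $k\ge1$ an integer and $0<\sigma\le1$. Fix $\delta\in(0,1)$ with
\[
\delta\le1+a-pb,\qquad\delta\le1+b-qa,\qquad(1+\delta)p<m-a.
\]
Put $\rho=v_0-u$, $\ell=\ell_0\rho^{1+\delta}$ and $J_u=[v_0-\ell,v_0+\ell]$. Near
$(t,r)=(0,r_0)$ the solution is smooth and $Y_1Y_2\ne0$. Fix $u_1$ slightly larger than
$-v_0$, and take $\ell_0$ so small that $\{u_1\}\times J_{u_1}$ lies in this
neighborhood. Define $W_i=Y_i-\frac12\int_{v_0}^vF_i\,dv'$. By \eqref{Y},
\begin{equation}\label{W}
\pa_uW_i=\tfrac12F_i-c_n\int_{v_0}^vr^{-2}Y_i\,dv'
\qquad\text{modulo functions of $u$ alone}.
\end{equation}

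Let $[h]$ be the $C^{0,\sigma}$ seminorm of $\pa_v^kh$ on $J_u$, and let
$\|h\|=\ell^{-p}\sup_{J_u}|h|+[h]$. The quantities $[Y_i]$ are locally bounded on
$[u_1,v_0)$. Indeed, on a small rectangle the Picard iterates are bounded. By
\eqref{W}, \eqref{holder} and interpolation, their seminorms satisfy
$e_{l+1}(u)\le C+\frac12e_l(u)+C\int^ue_l$, provided that the seminorm is finite on the
edge where $u$ is smallest. So they stay bounded, and we pass from each rectangle to
the next.

Since $p$ is not an even integer, $|j|^p$ is not a polynomial on $\mathbb Z$. Hence
there is a finite difference
\[
D_hf=h^{-p}\sum_{|j|\le L}\lambda_jf(v_0+jh)
\]
that annihilates polynomials of degree at most $k+1$ and has $D_h|v-v_0|^p=1$. Note
that $|D_hf|\lesssim[f]$ when $Lh\le\ell$.

\emph{Step 1: behavior at the vertex.} Put $H=\|Y_1\|+\rho^{b-a}\|Y_2\|$ and
$G=[W_1]+\rho^{b-a}[W_2]$. By \eqref{holder}, rescaled to $J_u$, and by \eqref{Mbound},
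\[
\|F_1\|+\rho^{b-a}\|F_2\|\lesssim(\rho^{a-pb}+\rho^{b-qa})H\lesssim\rho^{\delta-1}H.
\]
The supremum terms in $H$ are $O(\ell^{-p}\rho^{m-a})$, and this tends to $0$ as
$\rho\to0$. Integration in $v$ gains a factor $\ell$ in $\|\cdot\|$. Thus
$H\lesssim G+1$ if $\ell_0$ is small, and \eqref{W} gives
\[
[\pa_uW_1]+\rho^{b-a}[\pa_uW_2]\lesssim(\rho^{\delta-1}+\ell\rho^{-2})H
\lesssim\rho^{\delta-1}(G+1).
\]
Both $J_u$ and $\rho^{b-a}$ decrease with $u$. By Gronwall's lemma $G$ is bounded, and
so $[\pa_uW_1]\lesssim\rho^{\delta-1}$.

Fix $u$, and for small $h$ let $u_h>u$ be the point where $\ell=Lh$. There
$|D_hW_1|\lesssim\ell^{-p}\rho^{m-a}$, which tends to $0$ with $h$. Integrating from
$u$ to $u_h$, we obtain
\begin{equation}\label{vertex}
\limsup_{h\to0}|D_hW_1(u,\cdot)|\lesssim\rho^\delta.
\end{equation}
If $a=b$, the same holds for $W_2$.

\emph{Step 2: transport of the singularity.} On compact subintervals of $[u_1,v_0)$,
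Taylor's formula gives $D_hY_i=D_hW_i+O(h)$ and $\pa_uD_hW_i=\frac12D_hF_i+O(h)$.

Fix $u$ and write $Y_2=P+R$, where $P$ is the Taylor polynomial of degree $k$ at $v_0$
and $R=O(|v-v_0|^p)$. If $Y_2(u,v_0)\ne0$, expand $F_1$ about the smooth function
$r^{m-mp}|P|^p$. If $Y_2(u,v_0)=0$, then
$F_1=\rho^m|\pa_v\psi_t(u,v_0)|^p|v-v_0|^p+o(|v-v_0|^p)$. In both cases
\[
D_hF_1=B_1D_hY_2+S_1+o(1),\qquad B_1=p|\psi_t|^{p-2}\psi_t,\qquad
S_1=\rho^m|\pa_v\psi_t|^p\,\mathbf 1_{\{\psi_t=0\}},
\]
with coefficients evaluated at $(u,v_0)$. Likewise $D_hF_2=B_2D_hY_1+S_2+o(1)$, where
$B_2=q|\phi_t|^{q-2}\phi_t$, $S_2\ge0$, and $S_2=0$ if $q>p$. The errors are locally
bounded in $u$, uniformly in $h$. By dominated convergence and Gronwall's lemma,
$D_hW_i$ converges to the solution $\xi_i$ of
\[
2\xi_1'=B_1\xi_2+S_1,\qquad2\xi_2'=B_2\xi_1+S_2,\qquad\xi_1(u_1)=\xi_2(u_1)=0.
\]

Let $\sigma_i(u)=\frac12\int_{u_1}^uS_i$ and
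$E(u)=\sup_{[u_1,u]}(|\xi_1|+\rho^{b-a}|\xi_2|)$. By \eqref{Mbound},
\[
|\xi_1-\sigma_1|+\rho^{b-a}|\xi_2-\sigma_2|\le C_Mr_0^\delta E,
\]
where $C_M$ depends only on $M$ and the exponents. Choose $r_0$ with
$C_Mr_0^\delta\le1/4$. Then $E\le\frac43(\sigma_1+\sigma_2)$. If $p<q$, then
$\sigma_2=0$ and $\xi_1\ge\frac23\sigma_1$. If $p=q$, then $a=b$ and
$\xi_1+\xi_2\ge\frac23(\sigma_1+\sigma_2)$. In either case the left side tends to $0$
as $u\to v_0$, by \eqref{vertex}. Since $\sigma_1$ is nondecreasing, it vanishes
identically. This is the assertion.
\end{proof}

\subsection{Construction of the data}
\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) Fix $r_0=2v_0\le\eta/2$ as in Lemma~\ref{lem:rigid}. We construct data that violate
its conclusion. For $d\ll r_0$, consider the square
\[
Q=\{0\le u+v_0\le d,\ 0\le v_0-v\le d\}.
\]
One of its diagonals is the interval $r_0-2d\le r\le r_0$ on $t=0$. Let
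\[
\beta(u)=d\exp\Big(-\frac{d}{d-2(u+v_0)}\Big)\ \text{ if }u+v_0<d/2,\qquad
\beta(u)=0\ \text{ otherwise}.
\]
Then $|\beta^{(j)}|\le C\beta^{1-\iota}$ for all $j$ and all $\iota>0$, with $C$
depending on $j,\iota,d$. Solve \eqref{Y} in $Q$ with $Y_i=\lambda y_i$ and the
characteristic data
\[
y_i(u,v_0)=\beta(u),\qquad y_i(-v_0,v)=\beta(-v_0)+v_0-v.
\]
If $d$ and then $\lambda>0$ are small, Picard iteration gives a $C^1$ solution with
$-2\le z_i:=\pa_vy_i\le-1/2$. Hence $y_i\approx\beta+v_0-v$. The first equation reads
\begin{equation}\label{z}
\pa_uz_1=-c_nr^{-2}y_1+\tfrac p2\lambda^{p-1}r^{m-mp}y_2^{p-1}(\pa_uy_2+z_2),\qquad
y_i=\beta-\int_v^{v_0}z_i\,dv',
\end{equation}
and the second is similar. All bounds below are uniform in $\lambda$.

We first show that all $u$-derivatives of $z_i$ are bounded on $Q$. Suppose that this
holds up to order $l$. For $j\le l$ we then have
\[
|\pa_u^jy_i|\lesssim|\beta^{(j)}|+v_0-v\lesssim y_i^{1-\iota}.
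\]
Taking $l\iota<p-1$, we see that $y_2^{p-1}$ and $y_1^{q-1}$ have $l$ bounded
$u$-derivatives. Now \eqref{z} is a linear Volterra system in $v$ for
$(\pa_uz_1,\pa_uz_2)$, whose coefficients and free terms have $l$ bounded
$u$-derivatives. So the claim holds to order $l+1$.

Next consider $Q'=Q\cap(\{u+v_0\le d/4\}\cup\{v_0-v\ge d/4\})$, where the $y_i$ are
bounded below. There \eqref{z} is a linear system of ordinary differential equations in
$u$, with $z_i=-1$ at $u=-v_0$. Its coefficients are smooth functions of $r$, $y_i$ and
$\pa_uy_i$, which have one more $v$-derivative than $z_i$ and $\pa_uz_i$. By induction,
all derivatives of $y_i$ are bounded on $Q'$.

The set $Q'$ contains the diagonal $t=0$. On it put $g_\phi=r^{-m}Y_1$ and
$g_\psi=r^{-m}Y_2$, and solve the ordinary differential equations
\[
\Delta f_\phi=r^{-m}\pa_tY_1-g_\psi^p,\qquad\Delta f_\psi=r^{-m}\pa_tY_2-g_\phi^q
\]
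with zero data at $r_0$. Extend these four functions to a smooth radial $\bff$,
supported in $r_0/2<r<2r_0$, with $\|\bff\|_{C^N}=O(\lambda)\le\eta$. Then
\[
\phi=f_\phi+\int_0^tr^{-m}Y_1\,dt',\qquad\psi=f_\psi+\int_0^tr^{-m}Y_2\,dt'
\]
solve \eqref{sys} in the triangle $Q\cap\{t\ge0\}$. By local uniqueness, any solution
satisfying \eqref{Mbound} agrees with this one there. But then
$\psi_t=0\ne\pa_v\psi_t$ at $(u,v_0)$ for all $d/2<u+v_0<d$. This contradicts
Lemma~\ref{lem:rigid}.

(ii) We use the standard device of adding up small counterexamples with disjoint
supports. Let $(\ep_j)$ take each positive rational value infinitely often. Choose
disjoint balls $B(x_j,4\eta_j)\subset B_{1/2}$ with
$\eta_j\le2^{-j}\min(1,\ep_j)$. Let $\bff_j$ be given by (i) with $a=b=0$, $M=N=j$ and
$\eta=\eta_j$. The series $\bff=\sum_j\ep_j^{-1}\bff_j(\cdot-x_j)$ converges in
$C^\infty$.

Suppose that, for some rational $\ep$, there is a solution with
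$|\phi_t|,|\psi_t|\le M$ on $[0,T)\times B_1$. Take $j\ge M$ with $\ep_j=\ep$ and
$\eta_j\le T$. Consider the cone $|x-x_j|+t<4\eta_j$ for $t<\eta_j$. By local
uniqueness, the solution there is radial about $x_j$ and vanishes for
$|x-x_j|>\eta_j+t$. Its extension by zero contradicts the choice of $\bff_j$.

When $p=q$ we have $Y_1=Y_2$, so the two pairs of data can be taken equal. This gives
both statements for \eqref{scalar}.
\end{proof}

\subsection{Complete blow-up}
\begin{proof}[Proof of Theorem~\ref{thm:D}]
Choose radial $f,g\in C_c^\infty$ with $f=r^2/(2n)$ and $g=(1-r^2)/(2n)$ for $r\le2$.
For small $\ep$, the polynomial equation $\square\phi=\phi_t^p$ has a smooth radial
solution $\phi^*$ on $[0,1]\times\R^n$ with data $\ep(f,g)$. For $t+r\le2$,
\[
y:=\phi_t^*=\ep\Big(t+\frac{1-r^2-nt^2}{2n}\Big)+O(\ep^pt).
\]
Thus $y\ge0$ in the cone $v\le1/2$, and $\phi^*$ solves \eqref{scalar} there. Outside
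the cone, with $s=v-1/2$, we have
\begin{equation}\label{neg}
y\le-\frac{\ep s}{2n}\qquad\text{for }0\le t\le\frac s{2n},\quad0<s\le\frac12.
\end{equation}

Suppose that a solution $\phi$ on $[0,1)\times\R^n$ equals $\phi^*$ in the cone. Let
$\bar\phi$ be its spherical mean, $U=r^m(\bar\phi-\phi^*)$, and $z=r^{-m}U_t$. Write
$y_\pm=\max(\pm y,0)$. Since $p\ge3$ is odd,
\[
|y+z|^p-y^p\ge Vz+c_p(|z|^p+y_-^p),\qquad V=py_+^{p-1},\quad c_p>0.
\]
For $y\ge0$ this is uniform convexity, and for $y<0$ the left side is
$|y+z|^p+|y|^p$. By Jensen's inequality and \eqref{rad},
\begin{equation}\label{U}
E:=\pa_u\pa_vU+c_nr^{-2}U-VU_t\ge c_pr^m(|z|^p+y_-^p).
\end{equation}
Here $E$ is locally integrable for $r>0$, and $\|V\|_{C^1}=O(\ep^{p-1})$. The function
$U$ has zero Cauchy data and vanishes for $v\le1/2$.

Put $\rho=1/2-u$. For a large fixed $L$ and small $h$, consider the strip
\[
\mathcal D=\{t\ge0,\ 0\le s\le h,\ \rho\ge Lh\},
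\]
on which $t<1$ and $r\approx\rho$. For $P\in\mathcal D$, let $\mathcal D_P$ be the part
of $\mathcal D$ where $u\le u(P)$ and $v\le v(P)$, and let
$\Theta(P)=\iint_{\mathcal D_P}E\,du\,dv$. Since $\pa_u\pa_vU$ is integrable, $U$ is
continuous on $\mathcal D$. Integrate \eqref{U} over $\mathcal D_P$, and integrate the
term $VU_t$ by parts. This gives
\[
|U(P)-\Theta(P)|\le C(\ep^{p-1}+L^{-1})\sup_{\mathcal D_P}|U|
\le\tfrac13\sup_{\mathcal D_P}|U|.
\]
As $\Theta$ is nondecreasing in $u$ and $v$, we get
$\sup_{\mathcal D_P}|U|\le\frac32\Theta(P)$, and then $U\ge\Theta/2$.

Let $\Phi(u)=\Theta(u,1/2+h)$ and $u_1=-1/2+h$. For $u'\ge u_1$, the value
$U(u',1/2+h)$ is the integral of $U_t$ over a segment of length $2h$ in $\mathcal D$,
on which $r$ is constant. By H\"older's inequality, the integral of $r^m|z|^p$ over
this segment is at least a constant times $h^{1-p}\rho(u')^{-m(p-1)}\Phi(u')^p$. The
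segments with $u_1\le u'\le u$ are disjoint and lie in $\mathcal D_{(u,1/2+h)}$. So
does the part of the region in \eqref{neg} where $s\le h$. Therefore
\[
\Phi(u)\gtrsim\ep^ph^{p+2}+h^{1-p}\int_{u_1}^u\rho(u')^{-m(p-1)}\Phi(u')^p\,du'.
\]
The function $\Phi$ is finite up to $\rho=Lh$. Comparison with the corresponding
differential equation therefore forces
\[
\ep^{p(p-1)}h^{(p-1)(p+1-m)+1}\lesssim1.
\]
The exponent of $h$ is negative by hypothesis. Letting $h\to0$ gives a contradiction.
\end{proof}

\end{document}
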